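\documentclass{amsart}
\usepackage{amssymb,amsmath,amscd}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sT}{\mathcal T}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dR}{\mathrm{d}}
\newcommand{\rmap}{\mathbb R\mathrm{map}}
\newcommand{\uli}{\underline}
\newcommand{\smin}{\smallsetminus}
\DeclareMathOperator*{\holim}{holim}

\title[Diffeomorphisms of disks and graph complexes]{Diffeomorphisms of even-dimensional disks and graph complexes}
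\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the rational homotopy groups of the diffeomorphism group of a disk of even dimension $d\ge6$, and those of the homeomorphism group of $\RR^d$, in all degrees. Apart from Pontryagin and Euler classes, they are given by the homology of Kontsevich's graph complex. The proof uses multiple disjunction to approximate the moduli space of framed disks by a homotopy limit of moduli spaces of framed manifolds of large genus. Configuration space integrals provide compatible algebraic models for these.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Disks and graphs}
For $d-m\ge3$, Boavida de Brito and Weiss \cite{BW} describe the embedding space $\emb_\partial(D^m,D^d)$ in terms of derived maps $E_m\to E_d$ between little disks operads. Fresse, Turchin and Willwacher \cite{FTW} compute the rational homotopy groups of these mapping spaces by means of graphs. When $m=d$, the embedding space is the group $\Diff_\partial(D^d)$. Manifold calculus fails to converge there \cite{KK}, and the rational homotopy groups have been known only in certain ranges of degrees. We compute all of them when $d$ is even and at least $6$.

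For even $d$, let $\GC_d$ be Kontsevich's graph complex \cite{Kon}. It is spanned over $\QQ$ by the isomorphism classes of finite connected graphs with ordered edges and all vertices of valence at least $3$. Reordering the edges multiplies a graph by the sign of the permutation. A graph with $r$ vertices and $e$ edges has degree $(d-1)e-dr$. The differential, of degree $+1$, is the alternating sum of the contractions of the edges which are not loops. Discarding the graphs with loops does not change the cohomology \cite[Prop.~3.4]{Wil}.

\begin{thm}\label{thm-disk}
Let $d\ge6$ be even. For every $q\ge2$,
\[
\pi_q B\Diff_\partial(D^d)\otimes\QQ\;\cong\;H^q(\GC_d)^*\;\oplus\;
\begin{cases}\QQ&\text{if } q\in\{d-1,\,d+3,\,d+7,\dots\},\\ 0&\text{otherwise.}\end{cases}
\]
\end{thm}

Farrell and Hsiang \cite{FH} showed that these groups vanish in the concordance stable range. The second summand has its origin in Weiss's discovery of unexpected Pontryagin classes \cite{WeissPont}. Watanabe \cite{Wat} realized the part of the first summand which comes from trivalent graphs, and Botvinnik and Watanabe \cite{BoWa} develop his construction for graphs of higher valence. The closest earlier result is that of Kupers and Randal-Williams \cite{KRdisc}. They computed the groups in degrees up to about $2d$, and in all degrees outside a sequence of bands, which eventually overlap. Theorem~\ref{thm-disk} confirms, for even $d$, the answer predicted by the conjectural picture in \cite{RW}. We do not treat odd $d$, or $d=4$.

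\subsection{Configuration space integrals}
From now on $d=2n\ge6$. Let $W_{g,1}$ be the connected sum of $D^d$ and $g$ copies of $S^n\times S^n$. For $W=W_{g,1}$ with any framing, let $\sM(W)$ be the moduli space of framed $W$-bundles with trivialized boundary. More precisely, it is the base point component of the homotopy orbit space of $\Diff_\partial(W)$ acting on the space $\Fr_\partial(W)$ of framings which agree with the given one near the boundary.

There is a variant $\GC(V)$ of the real graph complex, recalled in section~\ref{sec-graphs}, in which graphs have legs labeled by $V=H^n(W,\partial W;\RR)$. For $V=0$ it is $\GC_d\otimes\RR$. We deduce theorem~\ref{thm-disk} from the following result, in which no stable range is assumed.

\begin{thm}\label{thm-main}
For every $g\ge0$ and $q\ge2$,
\[
\pi_q\,\sM(W_{g,1})\otimes\RR\;\cong\;H^q(\GC(V))^*\;\oplus\;
\begin{cases}\RR&\text{if } q\equiv d-1 \pmod 4,\\ 0&\text{otherwise.}\end{cases}
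\]
The projection to the first summand is induced by configuration space integrals.
\end{thm}

For $g=0$ these integrals are the characteristic classes of framed disk bundles defined by Kontsevich \cite{Kon}. So none of his classes vanish, and they account for nearly all of the cohomology.

\begin{cor}\label{cor-kon}
The ring $H^*(\sM(D^d);\RR)$ is the free graded commutative algebra on the Kontsevich classes of a basis of $H^*(\GC_d)$ and on one further class in each positive degree congruent to $d-1$ modulo $4$.
\end{cor}

Here is the idea. Attach $k$ blocks of very large genus to $W$. Keeping only the blocks in a subset $T$ of $\uli k=\{1,\dots,k\}$ gives a manifold $W_T$. By the Goodwillie--Klein disjunction theorem \cite{GK}, the map
\[
\sM(W)\longrightarrow\holim_{\emptyset\ne T\subset\uli k}\sM(W_T)
\]
is an isomorphism on homotopy groups in a range which grows with $k$, however large the blocks are. All terms on the right are in the stable range of Galatius and Randal-Williams \cite{GRW1,GRW2}, where the integrals can be shown to give a model. The graph complexes satisfy the same homotopy limit formula for an elementary reason. So the theorem descends from large genus to $W$.

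Several ingredients are borrowed. The integrals with labeled legs are those of Campos and Willwacher \cite{CW}, carried out in families. The stable cohomology of the moduli spaces is due to Kupers and Randal-Williams \cite{KRtor,KRalg,KRdisc}. The stable cohomology of the graph algebra, and its agreement with theirs, are due to Felder, Naef and Willwacher \cite{FNW}; see also \cite{KRlie}. What we add is the descent argument, and a choice of propagators for which the integrals are strictly compatible with the whole cube of moduli spaces.

\subsection{Further applications}
\subsubsection*{Homeomorphisms} Let $\TOP(d)$ be the group of homeomorphisms of $\RR^d$.

\begin{cor}\label{cor-top}
For even $d\ge6$ and all $i\ge2$,
\[
\pi_iB\TOP(d)\otimes\QQ\;\cong\;\big(\pi_i(B\Or\times K(\ZZ,d))\otimes\QQ\big)\;\oplus\;H^{i-d-1}(\GC_d)^*.
\]
\end{cor}

For $d-m\ge3$, the map $\TOP(d)/\TOP(d,m)\to\rmap(E_m,E_d)$ is an isomorphism on $\pi_i$ for $i>m$ by \cite{BW}, and for all $i$ by \cite{BWtorus}. Comparing corollary~\ref{cor-top} with the computation in \cite{FTW} gives a counterpart in codimension zero:
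\[
\pi_i\TOP(d)\otimes\QQ\;\cong\;(\pi_i\TOP\otimes\QQ)\;\oplus\;\pi_i\rmap(E_d,E_d^\QQ)\qquad\text{for } i>d.
\]
This is an isomorphism of abstract groups. We do not show that it is induced by the action of $\TOP(d)$ on the operad.

\subsubsection*{Growth} By theorems of Willwacher \cite{Wil} and Brown \cite{Brown}, the graph homology with first Betti number $l$ and $2l$ edges contains the degree $l$ part of the free Lie algebra on generators of degrees $3,5,7,\dots$. Therefore the rank of $\pi_{(d-2)l-d}B\Diff_\partial(D^d)$ grows at least exponentially with $l$.

\subsection*{Outline}
Section~\ref{sec-graphs} contains the algebra. In section~\ref{sec-stable} we collect what we need about moduli spaces of large genus. Section~\ref{sec-int}, the longest, constructs the integrals. The descent argument and the proofs of the results above are in section~\ref{sec-descent}. The appendix derives two statements of section~\ref{sec-stable} from the literature.

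Cohomology has real coefficients unless stated otherwise, and the Koszul sign rule is in force. For a simplicial set $X$, we write $\Omega^*(X)$ for the algebra of compatible smooth forms on its simplices.

\section{Graph complexes}\label{sec-graphs}

\subsection{Graphs with legs}
Let $V$ be a finite dimensional real vector space placed in degree $n$, with a nondegenerate graded symmetric element $\omega\in V\otimes V$. For a finite set $I$, let $R(I)$ be the free graded commutative algebra generated by
\begin{itemize}
\item elements $\eta_{ij}=\eta_{ji}$ of degree $d-1$, for $i,j\in I$, where $i=j$ is allowed;
\item a copy $V^{(i)}$ of $V$ for each $i\in I$.
\end{itemize}
A monomial is a \emph{graph} with vertex set $I$, edges $\eta_{ij}$ and legs labeled by $V$. The valence of a vertex counts legs as well as ends of edges. Let $R^{\ge3}(I)$ be the span of the graphs with all valences at least $3$.

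\begin{defn}
Put $\sG(V)=\bigoplus_{r\ge0}R^{\ge3}(\uli r)_{\Sigma_r}$, with degrees in the $r$-th summand lowered by $dr$. The product is disjoint union. The differential is $\delta'+\delta''$, where
\begin{itemize}
\item $\delta'$ cuts an edge: it is the derivation which vanishes on legs and takes $\eta_{ij}$ to the image $\omega_{ij}$ of $\omega$ under $V^{(i)}\otimes V^{(j)}\to R(I)$;
\item $\delta''$ contracts an edge: it is the sum over $i<j$ of $\partial/\partial\eta_{ij}$ followed by the identification of $i$ with $j$.
\end{itemize}
\end{defn}

The differential has square zero because the operators $\delta'$ and $\partial/\partial\eta_{ij}$ anticommute. The algebra $\sG(V)$ is free on the connected graphs. We write $\GC(V)$ for its complex of indecomposables.

A vertex of valence $v\ge3$ contributes at least $\frac{d-1}2v-d\ge\frac{d-3}2(v-2)$ to the degree. Hence a connected graph $\gamma$ with $r$ vertices, $e\ge r-1$ edges and $s$ legs satisfies
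\begin{equation}\label{eqn-deg}
\deg\gamma\;\ge\;\tfrac32(2e+s-2r)\;\ge\;\tfrac32\max\{r,\,s-2\}.
\end{equation}
So $\sG(V)$ has finite type, with generators in degrees $\ge2$. It is a Sullivan algebra because the differential lowers the number of edges. The connected graphs with at most $L$ vertices generate a Sullivan subalgebra $\sG_L(V)$, with indecomposables $\GC_L(V)$. It agrees with $\sG(V)$ in degrees $\le L$.

\subsection{Large dimension}
For a finite set $P$ with $|P|\ge3$, let $c_P\colon V^{\otimes P}\to\sG(V)$ be given by the graph with one vertex, no edges and legs $P$. For $|P|=2$, let $c_P\colon V^{\otimes P}\to\RR\subset\sG(V)$ be the pairing dual to $\omega$. A \emph{partition} of a finite set $S$ will always have all parts of cardinality at least $2$. For a partition $\Pi$, let $c_\Pi\colon V^{\otimes S}\to\sG(V)$ be the product of the $c_P$ for $P\in\Pi$.

Let $\Gamma$ be a subgroup of $\mathrm{Aut}(V,\omega)$ whose Zariski closure contains the identity component. We grade spaces of maps out of $V^{\otimes S}$ by the degree in the target.

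\begin{lem}[compare \cite{FNW}]\label{lem-koszul}
Fix $m$ and $S$. If $\dim V$ is large enough, the $c_\Pi$ form a basis for the cohomology of $\Hom_\Gamma(V^{\otimes S},\sG(V))$ in degrees $\le m$.
\end{lem}

\begin{proof}
Filter by the number of vertices, so that only $\delta'$ remains. Note that $\delta'$ preserves all valences. Fix $r$. By the two fundamental theorems of invariant theory, in any given range of degrees and for $\dim V$ large,
\[
\Hom_\Gamma\big(V^{\otimes S},\mathrm{Sym}(V^{(1)}\oplus\dots\oplus V^{(r)})\big)
\]
is a free module over the polynomial ring on the $\omega_{ij}$ with $i\le j$. A basis is given by the ways of pairing off some elements of $S$ and assigning each of the others to a vertex. Now $\Hom_\Gamma(V^{\otimes S},R(\uli r))$ with the differential $\delta'$ is the Koszul complex of this module, so its cohomology has the same basis. Imposing the valence condition and dividing by $\Sigma_r$ leaves exactly the $c_\Pi$. They have no edges, so they are cocycles for the full differential.
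\end{proof}

\subsection{Orthogonal sums}
Let $V=V_0\oplus\dots\oplus V_k$ be an orthogonal sum. For $T\subset\uli k$ put $V_T=V_0\oplus\bigoplus_{a\in T}V_a$. Orthogonal projections respect the elements $\omega$. They make $T\mapsto\sG_L(V_T)$ into a contravariant cube of differential graded algebras.

\begin{lem}\label{lem-algcube}
The total homotopy fiber of the covariant cube of chain complexes $T\mapsto\GC_L(V_T)^*$ has no homology in degrees less than $k/2-3$.
\end{lem}

\begin{proof}
In each degree, the cube of vector spaces splits according to the set of those $a\in\uli k$ for which some leg has its label in $V_a$. A summand is constant in the direction of any $a$ which does not occur, and then its total complex is exact. By~\eqref{eqn-deg}, such an $a$ always exists in degrees less than $\frac32(k-2)$. Forming the total homotopy fiber lowers degrees by at most $k$.
\end{proof}

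\section{Moduli spaces of large genus}\label{sec-stable}

\subsection{Twisted cohomology}
In this section $W=W_{g,1}$ and $\sM=\sM(W)$. Put $V=H^n(W,\partial W)$ and $H=V^*$. Lower bounds on $g$ will not depend on the framing. The results of the section are in substance those of \cite{KRtor,KRalg,KRdisc}.

Let $\pi\colon E\to\sM$ be the universal bundle. The pair $(W,\partial W)$ has no cohomology below degree $n$. Hence there is a unique class $\varepsilon\in H^n(E,\partial E;H)$ which restricts to the identity of $V$ on each fiber. For a partition $\Pi$ of $S$ put
\[
\kappa_\Pi=\prod_{P\in\Pi}\pi_!(\varepsilon^{P})\in H^*(\sM;H^{\otimes S}).
\]
When $|P|=2$, the factor $\pi_!(\varepsilon^P)$ is the intersection pairing.

\begin{prop}\label{prop-twisted}
Fix $m$ and $S$. If $g$ is large enough, the $\kappa_\Pi$ form a basis for $H^*(\sM;H^{\otimes S})$ in degrees $\le m$. In particular $\sM$ has no reduced real cohomology in these degrees.
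\end{prop}

This is proved in the appendix, as is the next proposition.

\subsection{The Torelli cover}
Let $\Gamma$ be the image of $\pi_1\sM$ in $\mathrm{GL}(V)$. Let $\sT\to\sM$ be the associated connected covering, with group $\Gamma$.

\begin{prop}\label{prop-qual}
For large $g$ the following hold.
\begin{itemize}
\item[(i)] $\Gamma$ has finite index in $\mathrm{Sp}_{2g}(\ZZ)$ if $n$ is odd, and in $\Or_{g,g}(\ZZ)$ if $n$ is even.
\item[(ii)] $\sT$ is nilpotent and of finite rational type.
\item[(iii)] The $\Gamma$-module $H^q(\sT)$ is a finite sum of summands of tensor powers $V^{\otimes t}$, where $t$ is bounded in terms of $q$ and $d$ alone.
\end{itemize}
\end{prop}

We use Borel's theorem \cite{Bor1,Bor2} in the following form. Let $B^*$ be the polynomial ring on generators $x_j$ of degree $4j-d$, for $4j>d$. There are ring maps $B^*\to H^*(\Gamma)$, compatible with increasing $g$ and with passing to subgroups of finite index. If $U$ is a summand of $V^{\otimes t}$ and $g$ is large compared with $p$ and $t$, they induce an isomorphism
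\begin{equation}\label{eqn-borel}
B^p\otimes U^\Gamma\;\cong\;H^p(\Gamma;U).
\end{equation}
In the range of proposition~\ref{prop-twisted}, the class $x_j$ is the transgression of a unique class $y_j\in H^{4j-d-1}(\sT)^\Gamma$. Namely, $y_j$ is the image of $x_j$ under
\[
H^{4j-d}(B\Gamma,*)\to H^{4j-d}(\sM,\sT)\cong H^{4j-d-1}(\sT).
\]
This description shows that the $y_j$ are compatible with boundary connected sum. Let $\Lambda[y]$ be the exterior algebra on them.

\begin{prop}\label{prop-torelli}
Fix $m$ and $S$. If $g$ is large enough, the map
\[
\Lambda[y]\otimes H^*(\sM;H^{\otimes S})\longrightarrow\Hom_\Gamma(V^{\otimes S},H^*(\sT))
\]
is an isomorphism in degrees $\le m$.
\end{prop}

\begin{proof}
Call the source $F'$ and the target $F$. By proposition~\ref{prop-qual} and~\eqref{eqn-borel}, the Serre spectral sequence $E$ of $\sM\to B\Gamma$ with coefficients in $H^{\otimes S}$ has $E_2=B\otimes F$ in as large a range as we wish. Let $E'$ be the spectral sequence with $E'_2=B\otimes F'$ in which $y_j$ transgresses to $x_j$ and $H^*(\sM;H^{\otimes S})$ consists of permanent cycles. Multiplication gives a map $E'\to E$. The page $E'_\infty$ is $H^*(\sM;H^{\otimes S})$, in column $0$.

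Suppose that $F'\to F$ is an isomorphism below degree $q$. In the rows below $q$, the two spectral sequences then have the same permanent cycles, and the same boundaries originating in those rows. In $E'$, every permanent cycle in a positive column is eventually a boundary. So the same is true of $E$ in the rows below $q$. This has two consequences, for both spectral sequences. The term at $(0,q)$ on the last page is $H^q(\sM;H^{\otimes S})$. And for each $r\ge2$, the image of the differential $d_r$ leaving $(0,q)$ consists of all permanent cycles at $(r,q-r+1)$ on page $r$, a group which depends only on the rows below $q$. Thus $F'\to F$ in degree $q$ is an isomorphism on the quotients of a finite filtration.
\end{proof}

\section{Propagators and integrals}\label{sec-int}

\subsection{Preview}
We want maps from the algebras $\sG_L(V_T)$ to the forms on the Torelli covers of the spaces $\sM(W_T)$, strictly natural in $T$. To get them we place all the $W_T$ in one open manifold $N$ and always integrate over $N$. Naturality then means that an integral vanishes if a leg lies in a block $a\notin T$. We arrange this by spreading the blocks out in a plane. When $x$ is much further from $W_T$ than $y$ is, the propagator will depend on $y$ only through its projection to the plane. A dimension count then confines the integrands to a neighborhood of $W_T$. Dimension counts of this kind go back to \cite{Kon} and \cite{KT}.

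\subsection{Propagators}
Let $\vol$ be the round form of total volume $1$ on $S^{d-1}$. It is invariant under the antipodal map because $d$ is even. For a map $f$ to $\RR^d\smin0$ we write $f^*\vol$ for its pullback along $f/|f|$.

Let $E\to\Delta^p$ be a smooth oriented bundle whose fiber $U$ is diffeomorphic to the interior of some $W_{g,1}$. Let $E[r]$ be the fiberwise Fulton--MacPherson--Axelrod--Singer completion of the space of $r$ distinct ordered points \cite{AS}. It is proper over the fiberwise product $E^r$. The fiberwise boundary of $E[2]$ is the bundle $SE$ of vertical tangent rays. A form on $SE$ is \emph{basic} if it is pulled back from $E$. An \emph{angular form} is a closed, antipodally invariant $(d-1)$-form $\lambda$ on $SE$ with integral $1$ over each sphere. A framing $\ell$ gives an angular form $\ell^*\vol$.

Put $V=H^n_c(U)$, and let $\omega\in V\otimes V$ be dual to the intersection pairing, with a universal sign fixed in the proof below. Let $\alpha$ be a linear choice of closed, compactly supported forms on $E$ representing the elements of $V$. Applying $\alpha$ to both factors of $\omega$ gives a $d$-form $\alpha(\omega)$ on $E^2$.

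\begin{defn}
A \emph{propagator} for $(\lambda,\alpha)$ is a $(d-1)$-form $\eta$ on $E[2]$, invariant under interchange of the two points, such that
\[
\dR\eta=\alpha(\omega),\qquad \eta|_{SE}=\lambda+\theta\quad\text{with $\theta$ basic}.
\]
\end{defn}

We regard $\theta$ as a form on $E$. Then $\dR\theta$ is the restriction of $\alpha(\omega)$ to the diagonal.

\begin{lem}\label{lem-ext}
Suppose that propagators for $(\lambda,\alpha)$ are given, compatibly, over $\partial\Delta^p$ and outside a compact subset of $E^2$. Then there is a propagator on $E[2]$ which agrees with them over $\partial\Delta^p$ and outside a larger compact subset.
\end{lem}

\begin{proof}
Let $C$ be the complex of compactly supported forms on $E[2]$ which vanish over $\partial\Delta^p$ and are basic on $SE$. It contains the complex of compactly supported forms on $E^2$ vanishing over $\partial\Delta^p$. Both surject onto the corresponding complex for $E$, and both kernels compute the compactly supported cohomology of the complement of the diagonal, relative to $\partial\Delta^p$. Hence
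\[
H^i(C)=H_c^{i-p}(U\times U).
\]
The group $H^j_c(U\times U)$ is zero for $j<d$, and is $V\otimes V$ for $j=d$.

Extend the given forms to any form $\eta_1$ for which $\eta_1|_{SE}-\lambda$ is basic. Then $\dR\eta_1-\alpha(\omega)$ is a $d$-cocycle in $C$. It is exact if $p>0$. If $p=0$, its class is detected by integration over the blow-ups of products $A\times A'$ of transverse embedded $n$-spheres, because the intersection form is nondegenerate. By Stokes's theorem the integral of $\dR\eta_1$ is the intersection number of $A$ and $A'$, up to a universal sign. We choose the sign of $\omega$ so that this is also the integral of $\alpha(\omega)$. So the cocycle is exact in all cases. Subtract a primitive from $\eta_1$ and symmetrize.
\end{proof}

\subsection{The reference manifold}\label{subsec-ref}
Fix a framed copy $M_0$ of $W_{g,1}$ and integers $k\ge2$, $L$ and $G$. Let $M_1,\dots,M_k$ be copies of $W_{G,1}$. Write points of $\RR^d=\RR^2\times\RR^{d-2}$ as $x=(x',x'')$.

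Put $z_0=0$ and choose distinct points $z_1,\dots,z_k$ on a circle about $0$ in $\RR^2$. For $T\subset\uli k$, let $P_T\subset\RR^2$ be the closed $1$-neighborhood of the union of the segments $[0,z_a]$ for $a\in T\cup\{0\}$. It is star-shaped. By dilating the circle we ensure that
\begin{equation}\label{eqn-far}
\mathrm{dist}(z_a,P_T)>2L+3\qquad\text{for }a\in\uli k\smin T.
\end{equation}
Form a manifold $N$ by inserting $M_a$ into $\RR^d$ at $(z_a,0)$, for $0\le a\le k$. Thus there is a smooth proper map
\[
c=(c',c'')\colon N\to\RR^d
\]
which collapses each $M_a$ to $(z_a,0)$ and is a diffeomorphism over the complement of these points. Let $N_a$ be the preimage of the open ball of radius $1/2$ about $(z_a,0)$. Let $W_T\subset N$ be obtained by joining each $M_a$ with $a\in T$ to $M_0$ by a thin $1$-handle along $[0,z_a]$. Then $W_\emptyset=M_0$ and $W_T\cong W_{g+|T|G,1}$. Put $V_a=H^n(M_a,\partial M_a)$, so that $V_T=H^n(W_T,\partial W_T)$. Define a proper function on $N$ by
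\[
\rho_T(x)=\max\{\,|c''(x)|-1,\ \mathrm{dist}(c'(x),P_T)\,\}.
\]
It vanishes near $W_T$. The open set $U_T=\{\rho_T<2\}$ is diffeomorphic to the interior of $W_T$.

We now choose reference data $\ell_0,\lambda_0,\alpha_0,\eta_0$.

\smallskip
\emph{The framing and the angular form.} Extend the framing of $M_0$ to a framing $\ell_0$ of a neighborhood of $W_{\uli k}$ which is Euclidean outside a compact subset of $\bigcup N_a$. Choose a metric connection on $TN$ which is the trivial connection of $\ell_0$ near $W_{\uli k}$ and is Euclidean outside a compact subset of $\bigcup N_a$. It determines an antipodally invariant $(d-1)$-form $\psi$ on $SN$ with fiber integral $1$. The form $\dR\psi$ is basic (up to sign it is the Euler form), with compact support in $N\smin W_{\uli k}$. That open set is connected and unbounded, so $\dR\psi=\dR\zeta$ for a form $\zeta$ on $N$ which vanishes near $W_{\uli k}$. Put $\lambda_0=\psi-\zeta$. This angular form equals $\ell_0^*\vol$ near $W_{\uli k}$. Outside a compact subset of $\bigcup N_a$ it differs from the Euclidean angular form by a basic form.

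\smallskip
\emph{The representatives.} Choose $\alpha_0$ so that $\alpha_0(V_a)$ is supported in the interior of $M_a$.

\smallskip
\emph{The propagator.} Choose a smooth map $u\colon\RR^{d-2}\times\RR^{d-2}\to\RR^{d-2}$ such that
\begin{itemize}
\item $u(w,v)=-u(v,w)$, and $\langle u(v,w),v-w\rangle>0$ for $v\ne w$;
\item $u(v,w)=v-w$ near the diagonal, and $u(v,w)=v/|v|$ if $|v|\ge|w|+1$.
\end{itemize}
It exists by a partition of unity. Let $\chi\colon\RR^2\to[0,1]$ be a smooth even function, supported in the open unit disk and equal to $1$ near $0$. The map
\[
\Phi(x,y)=\big(x'-y',\ \chi(x'-y')\,u(x'',y'')\big)
\]
is antisymmetric, nonzero off the diagonal, and equal to $x-y$ near the diagonal. So $(\Phi\circ(c\times c))^*\vol$ is a propagator for $(\lambda_0,\alpha_0)$ outside a compact subset of $\bigcup N_a\times N_a$. Apply lemma~\ref{lem-ext} to each $N_a$. We obtain a propagator $\eta_0$ on $N[2]$ which is given by this formula unless both points lie in the same $N_a$.

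Let $b$ be the closed form, on the open subset of $N\times\RR^2$ where $c''(x)\ne0$ or $|c'(x)-z|>1$, obtained by pulling back $\vol$ along
\[
(x,z)\mapsto\big(c'(x)-z,\ \chi(c'(x)-z)\,c''(x)/|c''(x)|\big).
\]
The property of $\eta_0$ which we need, for all $T$ at once, is
\begin{equation}\label{eqn-key}
\eta_0(x,y)=b(x,c'(y))\qquad\text{on the open set }\rho_T(x)>\rho_T(y)+1.
\end{equation}
Indeed, such points do not lie in the same $N_a$. They satisfy $|c'(x)-c'(y)|>1$ or $|c''(x)|>|c''(y)|+1$, and in either case the two maps to $\RR^d\smin0$ agree.

\subsection{Admissible data}
A \emph{$T$-bundle} over $\Delta^p$ is a smooth framed $W_T$-bundle, identified with the product bundle framed by $\ell_0$ near the boundary, and extended trivially to a bundle $E$ with fiber $N$. We call the $W_T$-bundle the \emph{moving part} of $E$. For definiteness, bundles are embedded in $\Delta^p\times\RR^\infty$, in a fixed way outside the moving part. The $T$-bundles then form a simplicial set whose base point component is a model for $\sM(W_T)$. A $T$-bundle is also a $T'$-bundle when $T\subset T'$.

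A $T$-bundle has an angular form $\lambda$, given by the framing on the moving part and by $\lambda_0$ elsewhere. The function $\rho_T$ is defined on it, being zero on the moving part.

Let $h\colon E\to\RR^2$ be a smooth map which takes the moving part into the interior of $P_T$, and which agrees with $c'$ outside a compact subset of the interior of the moving part. Define a symmetric form $\eta_h$ on the part of $E[2]$ where at least one point has $\rho_T>1$ by
\[
\eta_h(x,y)=\begin{cases}\eta_0(x,y)&\text{if neither point is in the moving part},\\ b(x,h(y))&\text{if $y$ is in or near the moving part.}\end{cases}
\]
The two formulas agree on their overlap by~\eqref{eqn-key}.

\begin{defn}
\emph{Admissible data} on a $T$-bundle consist of
\begin{itemize}
\item[(a)] a map $h$ as above;
\item[(b)] representatives $\alpha$ which agree with $\alpha_0$ on $V_a$ for $a\in\uli k\smin T$, and which for the classes of the moving part are supported in its interior;
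\item[(c)] a propagator $\eta$ for $(\lambda,\alpha)$ which agrees with $\eta_h$ outside a compact subset of the region where both points have $\rho_T<2$.
\end{itemize}
Let $\sM_T$ be the simplicial set of $T$-bundles with admissible data, restricted to the component of the base point $(N,\ell_0,c',\alpha_0,\eta_0)$. Let $\sT_T$ be its Torelli cover. Its simplices carry in addition an identification of $V_T$ with the degree $n$ cohomology of the moving part.
\end{defn}

\begin{lem}\label{lem-model}
Forgetting the admissible data is a weak equivalence $\sM_T\to\sM(W_T)$. For $T\subset T'$ we have $\sM_T\subset\sM_{T'}$, and hence a map $\sT_T\to\sT_{T'}$.
\end{lem}

\begin{proof}
For the first claim we extend admissible data from $\partial\Delta^p$ to $\Delta^p$. The map $h$ extends because the interior of $P_T$ is diffeomorphic to $\RR^2$. The obstruction to extending a representative lies in $H^{n+1-p}(W_T,\partial W_T)$. This group is zero for $p\ge2$. For $p=1$ the obstruction vanishes because the two given forms represent the same class, and for $p=0$ there is nothing to prove. Next, $\eta_h$ is a propagator for $(\lambda,\alpha)$ wherever it is defined. So $\eta$ extends by lemma~\ref{lem-ext}, applied with fiber $U_T$.

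For the second claim, note that $P_T\subset P_{T'}$ and $\rho_{T'}\le\rho_T$. By~\eqref{eqn-key} for $T'$, the form $\eta_h$ defined with $T'$ is a restriction of the one defined with $T$.
\end{proof}

\subsection{The integrals}
Take a simplex of $\sT_T$ and a graph $\gamma\in R^{\ge3}(\uli r)$ with labels in $V_{\uli k}$. Let $\xi_\gamma$ be the form on $E[r]$ obtained by substituting $\eta(x_i,x_j)$ for $\eta_{ij}$ when $i\ne j$, the form $\theta(x_i)$ for $\eta_{ii}$, and $\alpha(v)(x_i)$ for a leg $v$ at $i$.

\begin{lem}\label{lem-support}
The form $\xi_\gamma$ vanishes wherever $\rho_T(x_i)>2r$ for some $i$.
\end{lem}

\begin{proof}
Take a configuration with such a point. One of the $r$ disjoint intervals $[2j-1,2j]$, for $1\le j\le r$, contains none of the numbers $\rho_T(x_i)$. Let $J$ be the nonempty set of vertices with $\rho_T(x_i)>2j$. Suppose that there are $e$ edges with both ends in $J$, that there are $f$ edges with exactly one end in $J$, and that $J$ carries $s$ legs. Then $2e+f+s\ge3|J|$.

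Near our configuration, the forms attached to the $e$ edges and the $s$ legs are the reference forms on $N$. The form attached to an edge from $i\in J$ to $l\notin J$ is $b(x_i,h(x_l))$, by (c) and~\eqref{eqn-key}. So the product of all these forms is pulled back from a manifold of dimension $d|J|+2f$. Since $d\ge6$, its degree exceeds that dimension by
\[
(d-1)e+(d-3)f+ns-d|J|\;\ge\;\tfrac{d-1}2(2e+f+s)-d|J|\;\ge\;\tfrac{d-3}2|J|\;>\;0.\qedhere
\]
\end{proof}

In particular $\xi_\gamma$ has compact support. Its integral over the fibers of $E[r]\to\Delta^p$ is compatible with the simplicial operators and defines $I(\gamma)\in\Omega^*(\sT_T)$.

\begin{prop}\label{prop-int}
The integrals define maps of differential graded algebras
\[
I_T\colon\sG_L(V_T)\longrightarrow\Omega^*(\sT_T)
\]
which are natural in $T\subset\uli k$ and equivariant for the group $\Gamma_T$ of the covering $\sT_T\to\sM_T$.
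\end{prop}

\begin{proof}
The integral is invariant under $\Sigma_r$ because $d$ is even, and it is multiplicative by Fubini's theorem. Equivariance is clear.

We have $\dR\xi_\gamma=\xi_{\delta'\gamma}$. By Stokes's theorem, $\dR I(\gamma)-I(\delta'\gamma)$ is a sum over the codimension one faces of the fiber of $E[r]$. There is one face for each $J\subset\uli r$ with $|J|\ge2$. It is a bundle over the space of configurations in which $J$ has become a single point $x$. The fiber consists of the configurations of $J$ in the tangent space at $x$, modulo translation and scaling. Let $\gamma_J$ be the graph formed by the edges which join distinct vertices of $J$. It has no multiple edges, since the $\eta_{ij}$ are odd. On the face, $\xi_\gamma$ is the product of a form pulled back from the base and the form
\[
\prod_{ij\in\gamma_J}(\lambda_{ij}+\theta(x)),
\]
where $\lambda_{ij}$ is $\lambda$ evaluated on the ray from $x_j$ to $x_i$. We integrate this last form over the fiber.

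If $|J|=2$, the result is $\pm1$ when $\gamma_J$ has an edge and $0$ otherwise. So these faces contribute $\pm I(\delta''\gamma)$, with a universal sign. Replacing $I(\gamma)$ by $(-1)^rI(\gamma)$ if necessary, we make the sign positive.

If $|J|\ge3$, the result is zero, by Kontsevich's argument \cite{Kon}. There are three cases.
\begin{itemize}
\item Suppose that $\gamma_J$ has a vertex of valence $0$ or $1$. Forget that point, remembering the direction of its edge if it has one. This shows that the form is pulled back from a bundle with fibers of smaller dimension.
\item Suppose that $\gamma_J$ has a vertex $l$ of valence $2$, with neighbors $i$ and $j$. The involution $x_l\mapsto x_i+x_j-x_l$ is defined off a set of measure zero and preserves the orientation. It interchanges two factors of odd degree, so it changes the sign of the form.
\item Suppose that all valences in $\gamma_J$ are at least $3$. Then $|J|\ge4$, and $\gamma_J$ has at least $3|J|/2$ edges. Since $\theta^2=0$, each term of the expanded product has at least $3|J|/2-1$ factors $\lambda_{ij}$. Locally in $x$, the form $\lambda$ is pulled back from $S^{d-1}$ or from $SN$. So the product of these factors is pulled back from a manifold of dimension at most $d|J|-1$. Its degree exceeds this by at least $\frac{d-3}2|J|-d+2\ge d-4>0$.
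\end{itemize}
Thus $I$ is a map of differential graded algebras $\sG(V_{\uli k})\to\Omega^*(\sT_T)$. It commutes with restriction along $\sT_T\to\sT_{T'}$, because the integrand does not change.

Finally, suppose that $\gamma$ has at most $L$ vertices and a leg labeled by $V_a$ with $a\in\uli k\smin T$. The form attached to that leg is supported in $M_a$, where $\rho_T>2L$ by~\eqref{eqn-far}. So $\xi_\gamma=0$ by lemma~\ref{lem-support}. Hence the restriction of $I$ to $\sG_L(V_{\uli k})$ factors through $\sG_L(V_T)$.
\end{proof}

Fix $m<L$ and suppose that $G$ is large. Choose closed forms on $\sT_{\uli k}$ representing the classes $y_j$ of degree $\le m$, and restrict them to every $\sT_T$. Put
\[
A_T=\Lambda[\,y_j:\deg y_j\le m\,]\otimes\sG_L(V_T).
\]
We obtain maps $A_T\to\Omega^*(\sT_T)$ which are natural in $T$.

\begin{cor}\label{cor-stable}
If $G$ is large enough compared with $m$ and $T\ne\emptyset$, then $A_T\to\Omega^*(\sT_T)$ induces an isomorphism on cohomology in degrees $\le m$.
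\end{cor}

\begin{proof}
The complex $\Hom_{\Gamma_T}(V_T^{\otimes S},\Omega^*(\sT_T))$ is the de Rham complex of $\sM_T$ with coefficients in $(V_T^*)^{\otimes S}$. The forms $\alpha$ represent $\varepsilon$, so $I_T$ takes $c_\Pi$ to a representative of $\pm\kappa_\Pi$. By lemma~\ref{lem-koszul} and propositions~\ref{prop-twisted} and~\ref{prop-torelli}, the map $H^q(A_T)\to H^q(\sT_T)$ for $q\le m$ becomes an isomorphism on applying $\Hom_{\Gamma_T}(V_T^{\otimes S},-)$. This holds for all $S$ up to any prescribed cardinality, once $G$ is large. By~\eqref{eqn-deg} and proposition~\ref{prop-qual}, both modules are semisimple, with constituents occurring in tensor powers of $V_T$ of degree bounded independently of $G$. So the map is an isomorphism.
\end{proof}

\section{Descent}\label{sec-descent}

\subsection{Multiple disjunction}
A cube of spaces is \emph{$j$-cartesian} if the map from its initial term to the homotopy limit of the other terms is $j$-connected. We use the following case of \cite[Thm.~B]{GK}. Let $W$ be a compact $d$-manifold, and let $Q_1,\dots,Q_k\subset W$ be disjoint, where $k\ge2$. Suppose that each $Q_a$ is a finite disjoint union of handles of index $n\le d-3$ attached to $\partial W$. Put $Q_S=\bigcup_{a\in S}Q_a$. Then the cube $S\mapsto\emb(Q_S,W)$ of spaces of embeddings fixed on the attaching regions is $(3-d+k(d-n-2))$-cartesian.

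\begin{prop}\label{prop-descent}
The cube of loop spaces $T\mapsto\Omega\sT_T$ is $(2-d+k(n-2))$-cartesian, for all $L$ and $G$.
\end{prop}

\begin{proof}
Put $W=W_{\uli k}$. Let $Q_a$ be the union of the thickened cocores of the $2G$ handles of $M_a$. Removing $Q_a$ from $M_a$ leaves a disk. So for $S=\uli k\smin T$, the closure of $W\smin Q_S$ is a boundary connected sum of $W_T$ with disks. Extension by the identity therefore gives a weak equivalence, natural in $T$, from $\Diff_\partial(W_T)$ to the fiber of the restriction fibration
\[
\Diff_\partial(W)\to\emb(Q_S,W).
\]
The sources form a constant cube. Hence the cube $T\mapsto\Diff_\partial(W_T)$ is $(2-d+k(n-2))$-cartesian.

In the same way, $\Fr_\partial(W_T)$ is the fiber of the map which restricts framings from $W$ to $Q_S$. The target is a product over $a\in S$, and $k\ge2$, so the cube $T\mapsto\Fr_\partial(W_T)$ is homotopy cartesian. By lemma~\ref{lem-model}, $\Omega\sM_T$ is the homotopy fiber of the orbit map $\Diff_\partial(W_T)\to\Fr_\partial(W_T)$. And $\Omega\sT_T$ is the fiber of the map from $\Omega\sM_T$ to the discrete group $\Gamma_{\uli k}$. Taking fibers of a map to a homotopy cartesian cube preserves the estimate.
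\end{proof}

\subsection{Proof of the main theorem}
Let $A$ be a connected real Sullivan algebra of finite type, with indecomposables $QA$. Its realization $\langle A\rangle$ is the Kan complex whose $p$-simplices are the maps $A\to\Omega^*(\Delta^p)$. We recall the following from \cite{Sul,BG}. There is a natural isomorphism $\pi_i\langle A\rangle\cong H^i(QA)^*$ for $i\ge2$. If $X$ is nilpotent of finite rational type and $A\to\Omega^*(X)$ is an isomorphism on cohomology in degrees $\le m$, then the adjoint $X\to\langle A\rangle$ induces isomorphisms
\begin{equation}\label{eqn-sul}
\pi_iX\otimes\RR\cong\pi_i\langle A\rangle\qquad\text{for }2\le i\le m-1.
\end{equation}

The loop space of $\langle A\rangle$ is naturally linear. To see this, let $K(A)$ be the simplicial real vector space whose $p$-simplices are the chain maps $\xi\colon QA\to\Omega^{*-1}(\Delta^p)$. Such a $\xi$ gives an algebra map $A\to\Omega^*(\Delta^p\times[0,1])$, equal to $a\mapsto\xi(a)\wedge \dR t$ in positive degrees. This defines a natural map $K(A)\to\Omega\langle A\rangle$. It induces the isomorphisms $H^i(QA)^*\cong\pi_i\langle A\rangle$ and is a weak equivalence.

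\begin{proof}[Proof of theorem~\ref{thm-main}]
Fix $q\ge2$. Choose $k$ so that both $k/2-3$ and $2-d+k(n-2)$ exceed $q+1$. This is possible because $n\ge3$. Put $m=q+k+3$ and $L=m+1$. Then choose $G$ as in corollary~\ref{cor-stable}. The maps $A_T\to\Omega^*(\sT_T)$ give a map of cubes $\sT_T\to\langle A_T\rangle$, and so a commutative square
\[
\begin{CD}
\pi_{q-1}(\Omega\sT_\emptyset)\otimes\RR @>>> \pi_{q-1}(\Omega\langle A_\emptyset\rangle)\\
@VVV @VVV\\
\pi_{q-1}\big(\holim_{T\ne\emptyset}\Omega\sT_T\big)\otimes\RR @>>> \pi_{q-1}\big(\holim_{T\ne\emptyset}\Omega\langle A_T\rangle\big).
\end{CD}
\]
The groups on the right are real vector spaces by way of the $K(A_T)$.

The left vertical arrow is an isomorphism by proposition~\ref{prop-descent}. The cube $QA_T$ is the sum of $\GC_L(V_T)$ and a constant cube, so the right vertical arrow is an isomorphism by lemma~\ref{lem-algcube}.

For $T\ne\emptyset$, the space $\sT_T$ is nilpotent of finite rational type by proposition~\ref{prop-qual}, and~\eqref{eqn-sul} applies by corollary~\ref{cor-stable}. A homotopy limit over the punctured cube is built by $k-1$ rounds of homotopy pullbacks. Apply the five lemma to their Mayer--Vietoris sequences, which on the right consist of linear maps. Each round lowers the top of the range of isomorphisms by one. So the lower horizontal arrow is an isomorphism.

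It follows that $\pi_q\sM(W_{g,1})\otimes\RR=\pi_q\sT_\emptyset\otimes\RR$ is isomorphic to $H^q(QA_\emptyset)^*$. This is the sum of $H^q(\GC(V_0))^*$ and one copy of $\RR$ if $q$ is the degree $4j-d-1$ of some $y_j$. As $d$ is even, that happens exactly when $q\equiv d-1$ modulo $4$.
\end{proof}

\subsection{The disk}
\begin{proof}[Proof of theorem~\ref{thm-disk} and corollary~\ref{cor-top}]
By Morlet's theorem \cite[Essay V]{KS}, the forgetful map $\sM(D^d)\to B\Diff_\partial(D^d)$ is equivalent to
\[
\Omega^d_0\TOP(d)\to\Omega^d_0(\TOP(d)/\Or(d)).
\]
So theorem~\ref{thm-main} gives the rank of $\pi_i\TOP(d)$ for $i\ge d+2$. For $i\ge d$, the group $\pi_i\Or(d)$ has rank one if $i=4j-1$ with $j<n$, and is finite otherwise. It injects rationally into $\pi_i\TOP(d)$, because $B\Or\to B\TOP$ is a rational equivalence. Therefore $\pi_qB\Diff_\partial(D^d)$ is rationally the quotient of $\pi_{q+d}\TOP(d)$ by $\pi_{q+d}\Or(d)$. In the count of ranks, this removes the summands of degree $4j-d-1$ with $j<n$. Theorem~\ref{thm-disk} follows.

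The same formula gives corollary~\ref{cor-top} for $i\ge d+3$. The groups $\pi_i(\TOP(d)/\Or(d))$ are finite for $i\le d+1$ \cite[Essay V]{KS}. Together with the injectivity just used, this shows that $\pi_iB\Or(d)\to\pi_iB\TOP(d)$ is a rational isomorphism for $i\le d+2$. That proves the corollary in the remaining degrees.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-kon}]
The space $\sM(D^d)$ is a connected H-space of finite rational type. So its cohomology is freely generated by any set of classes which evaluates to a basis of the dual of $\pi_*\otimes\RR$. For $g=0$ the differential of $A_\emptyset$ is linear, and the isomorphism of theorem~\ref{thm-main} is evaluation of the classes $y_j$ and $I_\emptyset(\gamma)$, for graph cocycles $\gamma$. The rank of $\pi_1$ was determined in the previous proof. It remains to identify $I_\emptyset(\gamma)$, for $\gamma$ without loops, with Kontsevich's class up to sign.

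By lemma~\ref{lem-support} the integrands are supported where $\rho_\emptyset\le2L$, so the blocks $M_1,\dots,M_k$ can be omitted. We may then let $\lambda_0$ come from a framing which is Euclidean outside $N_0$, and take $h=c'$. We may also take $\theta=0$, because the space of two distinct points in $\RR^d$ has no compactly supported cohomology in degrees $\le d$. Kontsevich's class is the same integral for any closed propagator which, on the compactification at infinity, has the boundary values of $(x-y)^*\vol$; see \cite{Kon,Wat}.

To obtain these boundary values, modify $\Phi/|\Phi|$ on the pairs with at least one point very far away. Use $x/|x|$ where $y$ is in a fixed large ball, use $-y/|y|$ where $x$ is in that ball, and use $(x-y)/|x-y|$ elsewhere. All these vectors have positive inner product with $x-y$. So they can be patched by a symmetric partition of unity which is independent of $y$ where $\rho_\emptyset(y)\le2L$. The proof of lemma~\ref{lem-support} applies to the modified propagator. Hence the modification does not change any integrand with at most $L$ vertices.
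\end{proof}

\appendix
\section{Some postponed proofs}

\begin{proof}[Proof of proposition~\ref{prop-twisted}]
This is the argument of \cite[\S3]{KRtor}. For a based $n$-connected space $Z$ of finite type, let $\sM^Z$ be the moduli space of framed $W$-bundles with a map to $Z$ which is constant on the boundary. By \cite{GRW1,GRW2}, the Pontryagin--Thom map from $\sM^Z$ to a component of $\Omega^{\infty+d}\Sigma^\infty Z_+$ is a homology isomorphism in a range which tends to infinity with $g$. In that range, $H^*(\sM^Z)$ is therefore the free graded commutative algebra on the fiber integrals $\pi_!(u)$, where $u$ runs through a basis of $H^{>d}(Z)$.

Take $Z=K(\ZZ^S,n+1)$, with fundamental classes $u_s$ for $s\in S$. Then $\sM^Z\to\sM$ has as its fiber the torus $K(H^n(W,\partial W;\ZZ)^S,1)$. The pair $(W,\partial W)$ has cohomology only in degrees $n$ and $2n$. So on the universal bundle $u_s=\langle\iota_s,\varepsilon\rangle$ for a class $\iota_s\in H^1(\sM^Z;V)$, which restricts to the fundamental class of the $s$-th factor of the torus.

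Multiplying the coordinates of $\ZZ^S$ by positive integers $a_s$ gives endomorphisms of $\sM^Z$. Consider the part of $H^*(\sM^Z)$ on which they act by $\prod_sa_s$. By the Serre spectral sequence, pairing with $\prod_s\iota_s$ identifies $H^{*-|S|}(\sM;H^{\otimes S})$ with this part. On the other hand, $j(n+1)>d$ exactly when $j\ge2$. So this part has a basis consisting of the classes
\[
\prod_{P\in\Pi}\pi_!\Big(\prod_{s\in P}u_s\Big)=\pm\Big\langle\prod_{s\in S}\iota_s,\ \kappa_\Pi\Big\rangle
\]
for the partitions $\Pi$ of $S$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-qual}]
Statement (i) is in \cite{KRfr}. Let $\mathrm{Tor}\subset\Diff_\partial(W)$ be the subgroup acting trivially on $V$. The space $B\mathrm{Tor}$ is nilpotent and has algebraic rational cohomology, by the main theorems of \cite{KRalg}. We need to add framings and to make explicit a bound on tensor degrees.

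Put $\varpi=\pi_1\sM$. Call a family of finite dimensional $\varpi$-modules, indexed by $g$, \emph{bounded} if each has a finite filtration whose quotients are summands of $V^{\otimes t}$, with $t$ bounded independently of $g$. This property is preserved by subquotients, extensions, duals and tensor products. We apply the term to homotopy groups after tensoring with $\RR$.

First, $\pi_qB\Diff_\partial(W)$ is bounded for each $q\ge2$. We follow the proof in \cite{KRalg}. There is a fiber sequence
\[
\Diff_\partial(D^d)\to\Diff_\partial(W)\to\emb_{\partial/2}(W,W),
\]
where the embeddings fix half of the boundary \cite{WeissPont,Kup}. The homotopy groups of $\Diff_\partial(D^d)$ are finitely generated \cite{Kup}. The group $\varpi$ acts trivially on them, since the disk can be placed in a collar. Relative to half of its boundary, $W$ has handle dimension $n\le d-3$. So the Taylor tower of the embedding space converges, at a rate independent of $g$ \cite{GW,GK}. Its first stage is a space of bundle maps, with homotopy groups built from $V\otimes\pi_*W$ and $V\otimes\pi_*\Or(d)$. For $r\ge2$, the $r$-th layer is a relative section space over the unordered configuration space of $r$ points. The fiber is the total homotopy fiber of a cube of ordered configuration spaces of at most $r$ points in $W$ \cite{WeissEmb}.

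These ordered configuration spaces are simply connected. So the Federer spectral sequence builds the real homotopy groups of the layer from tensor products of two kinds of modules. The first kind is the cohomology of $W^r$ relative to the fat diagonal and the points with a coordinate in the fixed half of the boundary. The second kind is the homotopy groups of the configuration spaces, in degrees bounded in terms of $q$, $r$ and $d$. Modules of the first kind are bounded, by Mayer--Vietoris over the diagonals. The same argument and duality show that the homology of the configuration spaces is bounded. Their real homotopy groups are then bounded too, by the cobar spectral sequence. This proves the claim about $\pi_qB\Diff_\partial(W)$.

Next, $\pi_1B\mathrm{Tor}$ is an extension of $\Hom(H_n(W;\ZZ),S\pi_n\mathrm{SO}(n))$ by a finite group \cite{Kreck}, where $S\pi_n\mathrm{SO}(n)$ is the image of $\pi_n\mathrm{SO}(n)$ in $\pi_n\mathrm{SO}(n+1)$. For $q\ge1$ there is also an exact sequence of groups with $\varpi$-action
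\[
\pi_{q+d}\Or(d)\to\pi_q\Fr_\partial(W)\to H^n(W,\partial W;\pi_{q+n}\Or(d)).
\]
The action is trivial on the left term, and on the right term it factors through $\Gamma$. So $\pi_1\sT$ acts nilpotently on the homotopy groups of $\Fr_\partial(W)$. Since $\sT$ fibers over a covering space of the nilpotent space $B\mathrm{Tor}$, with fiber a component of $\Fr_\partial(W)$, it is nilpotent. Moreover its higher homotopy groups, and the lower central quotients of its fundamental group, are bounded. In particular they have finite rank, which proves (ii).

The Serre spectral sequences of the Postnikov tower, refined by the lower central series, now show that $H^q(\sT)$ is built from subquotients of tensor products of at most $q$ bounded modules. So it is bounded. For large $g$ its filtration splits, because~\eqref{eqn-borel} gives $H^1(\Gamma;U)=0$ for the modules $U$ concerned. This proves (iii).
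\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S.~Axelrod and I.~M.~Singer, \emph{Chern--Simons perturbation theory. II}, J. Differential Geom. 39 (1994), 173--213.
\bibitem{BW} P.~Boavida de Brito and M.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topol. 11 (2018), 65--143.
\bibitem{BWtorus} P.~Boavida de Brito and M.~Weiss, \emph{The torus trick for configuration categories}, arXiv:2401.00799.
\bibitem{Bor1} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974), 235--272.
\bibitem{Bor2} A.~Borel, \emph{Stable real cohomology of arithmetic groups. II}, in: Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981, 21--55.
\bibitem{BoWa} B.~Botvinnik and T.~Watanabe, \emph{Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.
\bibitem{BG} A.~K.~Bousfield and V.~K.~A.~M.~Gugenheim, \emph{On PL de Rham theory and rational homotopy type}, Mem. Amer. Math. Soc. 179 (1976).
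\bibitem{Brown} F.~Brown, \emph{Mixed Tate motives over $\ZZ$}, Ann. of Math. 175 (2012), 949--976.
\bibitem{CW} R.~Campos and T.~Willwacher, \emph{A model for configuration spaces of points}, Algebr. Geom. Topol. 23 (2023).
\bibitem{FH} F.~T.~Farrell and W.~C.~Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. 32, Part 1 (1978), 325--337.
\bibitem{FNW} M.~Felder, F.~Naef and T.~Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math. 29 (2023).
\bibitem{FTW} B.~Fresse, V.~Turchin and T.~Willwacher, \emph{The rational homotopy of mapping spaces of $E_n$ operads}, arXiv:1703.06123.
\bibitem{GRW1} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018), 215--264.
\bibitem{GRW2} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017), 127--204.
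\bibitem{GK} T.~G.~Goodwillie and J.~R.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015); arXiv:1407.6787.
\bibitem{GW} T.~G.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory, Part II}, Geom. Topol. 3 (1999), 103--118.
\bibitem{KS} R.~C.~Kirby and L.~C.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.
\bibitem{Kon} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, in: First European Congress of Mathematics, Vol.~II, Progr. Math. 120, Birkh\"auser, 1994, 97--121.
\bibitem{KK} M.~Krannich and A.~Kupers, \emph{The Disc-structure space}, Forum Math. Pi 12 (2024).
\bibitem{Kreck} M.~Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. 763, Springer, 1979, 643--663.
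\bibitem{KT} G.~Kuperberg and D.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.
\bibitem{Kup} A.~Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. 23 (2019), 2277--2333.
\bibitem{KRtor} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).
\bibitem{KRalg} A.~Kupers and O.~Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma 8 (2020).
\bibitem{KRfr} A.~Kupers and O.~Randal-Williams, \emph{Framings on $W_{g,1}$}, Q. J. Math. 72 (2021).
\bibitem{KRlie} A.~Kupers and O.~Randal-Williams, \emph{On the Torelli Lie algebra}, Forum Math. Pi 11 (2023).
\bibitem{KRdisc} A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. 38 (2025).
\bibitem{RW} O.~Randal-Williams, \emph{Diffeomorphisms of discs}, in: Proceedings of the International Congress of Mathematicians 2022, EMS Press, 2023.
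\bibitem{Sul} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.
\bibitem{Wat} T.~Watanabe, \emph{Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448; \emph{Addendum}, arXiv:2109.01609.
\bibitem{WeissEmb} M.~Weiss, \emph{Embeddings from the point of view of immersion theory, Part I}, Geom. Topol. 3 (1999), 67--101.
\bibitem{WeissPont} M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. 25 (2021), 3351--3424.
\bibitem{Wil} T.~Willwacher, \emph{M.~Kontsevich's graph complex and the Grothendieck--Teichm\"uller Lie algebra}, Invent. Math. 200 (2015), 671--760.
\end{thebibliography}
\end{document}
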